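\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\ord}{\mathrm{ord}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
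\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\title{$p$-adic Frobenius for Noncommutative Landau-Ginzburg Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dwork's Frobenius acts on the twisted de Rham cohomology of a Landau-Ginzburg model. Kontsevich conjectured that such an operator exists for every smooth and proper $\Z/2$-graded dg category over the $p$-adic integers. We prove this conjecture, with $p$ inverted, for all odd primes. The Frobenius is compatible with the canonical connection, with functors and with tensor products, and it depends only on the reduction of the category modulo $p$. To a category given only in characteristic $p$ we attach a $(\varphi,\nabla)$-module over the Robba ring.
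\end{abstract}

\maketitle

\section{Introduction}
\noindent
The de Rham cohomology of a Landau-Ginzburg model with potential $f$ is computed by the differential $ud+df\wedge$. If $u=1/\pi$, where $\pi^{p-1}=-p$, then Dwork's exponential turns the substitution $x\mapsto x^p$ into a chain map on overconvergent forms. Aldi and Peruni\v{c}i\'c \cite{AP} extended this Frobenius to the twisted sectors of an invertible polynomial and showed that a twist of it commutes with Berglund-H\"ubsch duality. Its eigenvalues are computed in \cite{AP2}. The construction is written in coordinates, and for the correct normalization \cite{AP} points to conjectures of Kontsevich, according to which the Frobenius should be an invariant of the category of matrix factorizations.

These conjectures \cite{K} concern arbitrary \emph{saturated} (smooth and proper) $\Z/2$-graded dg categories. The periodic cyclic homology of such a category is computed by a differential $\partial+uB$ and carries a canonical connection $\nabla$ along $u\partial_u$. For matrix factorizations it is twisted de Rham cohomology \cite{E,S}. Kontsevich predicted that over $\Z_p$ there is a canonical Frobenius isomorphism of modules with connection, which he wrote as an isomorphism between the homologies of $\partial+uB$ and $\partial+puB$. He also predicted that the eigenvalues extracted from it are Weil numbers.

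In this paper we construct the Frobenius. Let $p$ be odd, let $W$ be the ring of Witt vectors of a perfect field $k$ of characteristic $p$, and extend the Frobenius of $W$ to $W((u))[1/p]$ by
\begin{equation}\label{eq:phi}
\varphi(u)=-p\,u^p\,.
\end{equation}
Our main result (Theorem \ref{thm:main}) says that for every saturated $\Z/2$-graded dg category $\cA$ over $W$ there is a canonical horizontal isomorphism
\[
\Fr\colon \varphi^*\,\HP_*(\cA)[1/p]\xrightarrow{\ \cong\ }\HP_*(\cA)[1/p]\,.
\]
It is compatible with functors and tensor products, and it depends only on the reduction $\cA_k$. There is no assumption on the size of $\cA$ relative to $p$, nor on the Hodge-to-de Rham spectral sequence. The substitution \eqref{eq:phi} comes out of the construction, and Dwork's value $u=1/\pi$ is one of its fixed points. The power $u^p$ is needed because Frobenius multiplies the exponents of $\nabla$ by $p$, but the statement for $u\mapsto pu$ holds as well (Corollary \ref{cor:linear}). The theorem implies that the eigenvalues of the monodromy of $\cA$ have order prime to $p$, and that the monodromy of any saturated category over $\C$ is conjugate to a rational matrix. A category over $k$ need not lift to $W$, but it still determines a $(\varphi,\nabla)$-module over the Robba ring (Theorem \ref{thm:robba}). For finite $k$ this gives a Weil-Deligne representation.

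For $\Z$-graded categories the connection is trivial and the Frobenius is known. It was obtained under a bound on degrees in \cite{PVV}, building on work of Kaledin, and for odd $p$ in general by Petrov and Vologodsky \cite{PV} from Hesselholt's periodic topological cyclic homology \cite{H}. The Weil conjecture in that setting is studied in \cite{Ta}. These methods do not apply directly to a $\Z/2$-graded category, which is proper over $k[\beta^{\pm1}]$, $\deg\beta=2$, but not over $k$. One needs a commutative cyclotomic base for $k[\beta^{\pm1}]$, and the obvious lift of this ring to the sphere spectrum is only an $E_2$-ring \cite{L}. The closest result in the $\Z/2$-graded case is due to Chen \cite{C}, who used $p$-curvature to show that $\nabla$ is regular singular with quasi-unipotent monodromy. The substitution \eqref{eq:phi} also occurs in the conjecture of Bai, Pomerleano and Seidel on quantum connections \cite{BPS}.

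Our starting point is that the required base exists, although we do not obtain it from the sphere. Since $\TC(k)$ has no positive homotopy groups, the form $d\beta/\beta$ can be killed in $\THH(k[\beta^{\pm1}])$ without losing commutativity or the Frobenius. The resulting theory lives on the annulus $1/p\le|u|<1$, and its Frobenius relates the two boundaries. We use it to continue the theory out to Dwork's radius $|1/\pi|$. When the category lifts to $W$, we also continue it in to $u=0$.

We do not treat $p=2$ or $p$-torsion. We prove the Weil property only for quasi-homogeneous potentials (Theorem \ref{thm:weil}), a class which contains the sectors considered in \cite{AP}. The comparison with the operators of \cite{AP,AP2} is made only for eigenvalues, in examples.

Section 2 fixes notation. In Sections 3 and 4 we construct the base, the connection and the cyclotomic Frobenius. Section 5 contains the continuation to the Robba ring and Section 6 the comparison with the periodic cyclic homology of a lift. The main theorem is proved in Section 7. Section 8 deals with quasi-homogeneous potentials, and in Section 9 we compute two examples.

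\section{Saturated Categories}

Throughout, $p$, $k$ and $W$ are as above and $K=W[1/p]$. Degrees are homological. For a commutative ring $S$ let $R_S=S[\beta^{\pm1}]$, with $\deg\beta=2$ and zero differential. A $\Z/2$-graded dg category over $S$ is a dg category over $R_S$. We say that it is \emph{saturated over $S$} if it is smooth and proper over $R_S$, that is, dualizable up to Morita equivalence. Functors are taken in the Morita sense.

Let $X$ be a $\Z$-module spectrum with a $\Z$-linear action of $S^1$, and let $t$ be the generator of $\pi_{-2}\Z^{hS^1}$. We write
\[
X^-_*=\pi_*(X^{hS^1})\,.
\]
The spectrum $X^{hS^1}$ is $t$-complete and $X^{hS^1}/t\simeq X$. If $\pi_*X$ is even, then $X^-_*$ is even, $t$-adically complete and $t$-torsion free, with quotient $\pi_*X$. Moreover
\begin{equation}\label{eq:tate}
\widehat X:=(X^{tC_p})^{h(S^1/C_p)}\simeq \big(X^{hS^1}[1/t]\big)^\wedge_p\,.
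\end{equation}
Indeed, the generator for $S^1/C_p$ maps to $pt$. So both sides are $p$-complete, and modulo $p$ they agree by \cite[Lemma IV.4.12]{NS}.

Put $u=\beta t$. The periodic cyclic homology of a dg category $\cC$ over $R_S$ is the graded $S((u))[t^{\pm1}]$-module $\HP_*(\cC)=\HH(\cC/R_S)^-_*[1/t]$. Its components of degree $0$ and $1$ form the homology of $\partial+uB$.

The next lemma is a periodic version of the main result of \cite{AMN}.

\begin{lemma}\label{lem:perfect}
Let $A$ be an $E_\infty$-$\Z$-algebra with $S^1$-action such that $\pi_*A=\pi_0A[\beta^{\pm1}]$, with $\pi_0A$ regular noetherian of finite dimension. Let $M$ be an equivariant $A$-module whose underlying module is perfect. Then $M^{hS^1}$ is perfect over $A^{hS^1}$, and $M$ lies in the thick subcategory of equivariant modules generated by $A$.
\end{lemma}

\begin{proof}
Lift $\beta$ to $A^-_2$. The ring $A^-_0$ is $u$-complete and $u$-torsion free with quotient $\pi_0A$, so it is regular noetherian of finite dimension. The modules $M^-_i$ are derived $u$-complete, and $M^-_i/u\subseteq\pi_iM$ is finitely generated. By Nakayama's lemma $M^-_i$ is finitely generated, and it has finite projective dimension. Hence $M^{hS^1}$ is perfect. The equivariant map $A\otimes_{A^{hS^1}}M^{hS^1}\to M$ is an equivalence, because both sides are $M^{hS^1}/t$.
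\end{proof}

On such modules the functors $M\mapsto M^{hS^1}$ and $M\mapsto\widehat M$ therefore commute with tensor products and with base change.

A cyclotomic spectrum is a spectrum $X$ with an $S^1$-action and an equivariant map $\varphi\colon X\to X^{tC_p}$ \cite{NS}. We also write $\varphi$ for the induced map $X^{hS^1}\to\widehat X$. For an $E_\infty$-ring $R$, topological Hochschild homology is a Morita invariant symmetric monoidal functor from $R$-linear categories to cyclotomic $\THH(R)$-modules, and $\HH(\cC/R)=\THH(\cC)\otimes_{\THH(R)}R$; see \cite[\S2]{Mat}. We use the standard computations
\[
\pi_*\THH(k)=k[\sigma]\,,\qquad \THH(k)^-_*=W[\sigma,t]/(\sigma t-p)\,,\qquad \tau_{\ge0}\TC(k)=\Z_p\,,
\]
for which see \cite[\S IV.4]{NS} and \cite[\S6]{BMS}. The last one makes $\THH(k)$ an $E_\infty$-algebra over $\Z$ with its trivial cyclotomic structure. Thus the preceding discussion applies to $\THH(k)$-modules, and $\varphi(t)=pt$. On $W$ the map $\varphi$ is the Witt vector Frobenius.

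The following divided power estimate also underlies \cite{PV}.

\begin{lemma}\label{lem:rho}
The algebra $D=\HH(k/W)$ is connective and even. There is a homomorphism of graded $W[t]$-algebras $\rho\colon D^-_*\to K[t^{\pm1}]$ such that, for $y\in D^-_{2n}$, the number $t^n\rho(y)$ lies in $W$, and has valuation at least $(n+1)/2$ if $n\ge1$.
\end{lemma}

\begin{proof}
Resolve $k$ by the exterior $W$-algebra on a generator $e$ with $\partial e=p$. The reduced Hochschild complex has a basis $\sigma_j=1\otimes e^{\otimes j}$, $e\sigma_j$ for $j\ge0$. Both differentials kill $\sigma_j$, and after adjusting signs
\[
(\partial+tB)(e\sigma_j)=p\sigma_j-(j+1)t\sigma_{j+1}\,.
\]
So $D$ is even, and $D^-_{2n}$ consists of the series $\sum_{j\ge\max(n,0)}c_jt^{j-n}\sigma_j$ with $c_j\in W$, modulo the image of this differential. Set $\rho(\sigma_j)=p^j/(j!\,t^j)$. Convergence and the estimate follow from $j-\ord(j!)\ge(j+1)/2$ for $j\ge1$. Since $j!\,t^j\sigma_j=p^j$ in $D^-_*$, linearity gives $\rho(\sigma_jy)=\rho(\sigma_j)\rho(y)$. By continuity $\rho$ is multiplicative.
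\end{proof}

The composite of $\THH(k)^-_*\to D^-_*$ with $\rho$ sends $t$ to $ct$ for some $c\in1+p\Z_p$. We rescale $t$ and $\sigma$ in $\THH(k)^-_*$ so that $c=1$. The formulas $\sigma t=p$ and $\varphi(t)=pt$ still hold.

\section{The Periodicity Circle}

In this section we treat two cases together. In the \emph{de Rham case}, $S$ is a commutative ring and $h=\HH(-/S)$ takes values in $S$-modules with $S^1$-action. In the \emph{crystalline case}, $S=k$ and $h=\THH$ takes values in cyclotomic $\THH(k)$-modules. Put
\[
E=h(S)\,,\qquad \Lambda=h(R_S)\,.
\]
An additional \emph{weight} grading on the morphisms of a dg category induces one on its cyclic bar construction, compatibly with products and the circle action. Giving $\beta$ weight one, we get $\Lambda=\bigoplus_n\Lambda_n$.

Let $T=B\Z$, an $E_\infty$-group which should not be confused with the circle acting on $h$. Group algebras of $\Z$ and $T$ are given the trivial $S^1$-action and the trivial cyclotomic structure.

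\begin{proposition}\label{prop:circle}
There is a canonical map $E[T]\to\Lambda$ of $E_\infty$-$E$-algebras with $S^1$-action, which is cyclotomic in the crystalline case. It has weight zero, and the underlying $E[T]$-module of $\Lambda_n$ is free on $\beta^n$.
\end{proposition}

\begin{proof}
Let $\cP$ be the dg category of the modules $R_S[2n]$. Its objects are the integers, and the morphisms $m\to n$ have an $S$-basis $\beta^j$, $j\in\Z$, of degree $2(j+n-m)$ and weight $j$. Addition of objects and multiplication of morphisms make $\cP$ a strictly commutative monoid in weight graded dg categories. Let $\cP'$ and $\cP''$ be the subcategories spanned by the morphisms of weight zero and of degree zero, respectively. Their intersection is the linearization of the discrete category $\Z$.

The inclusions of the object $0$ are Morita equivalences $S\to\cP'$, $S\to\cP''$ and $R_S\to\cP$. Applying $h$ therefore gives a commutative square of $E_\infty$-$E$-algebras
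\[
\begin{CD}
E[\Z]@>>> h(\cP')\simeq E\\
@VVV @VVV\\
h(\cP'')\simeq E@>>>\Lambda\,.
\end{CD}
\]
Every cycle of morphisms in $\cP'$ or $\cP''$ has total weight zero. So the three corners other than $\Lambda$ are concentrated in weight zero.

An algebra map $E[\Z]\to E$ is the same as an $E_\infty$-map from $\Z$ to the multiplicative monoid of endomorphisms of the unit object $E$. This monoid is $\Omega^\infty S^{hS^1}=S$ in the de Rham case and $\Omega^\infty\TC(k)=\Z_p$ in the crystalline case. In both cases it is discrete. The two maps in the square send the generator of $\Z$ to the Euler characteristics of $S[2]$ and of $S$, which both equal $1$. Hence both are canonically homotopic to the augmentation, and the square defines a map
\[
E[T]=E\otimes_{E[\Z]}E\longrightarrow\Lambda\,.
\]

Let $\epsilon\in\pi_1\Lambda$ be the image of the generator of $H_1(T)$. Its image in $\HH_1(R_S/S)$ is the difference of two Hochschild chains bounding $\mathrm{id}_1-\mathrm{id}_0$, one in $\cP''$ and one in $\cP'$. Up to sign we may take $g^{-1}\otimes g$ in both cases, where $g\colon1\to0$ is $\beta$ in $\cP''$ and $\beta^0$ in $\cP'$. Forgetting the objects is a quasi-isomorphism from the Hochschild complex of $\cP$ to that of $R_S$. It sends these chains to $\beta^{-1}\otimes\beta$ and $1\otimes1$. Thus $\epsilon$ maps to $\pm d\beta/\beta$.

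The weight $n$ part of $\HH_*(R_S/S)$ has the basis $\beta^n$, $\beta^{n-1}d\beta$. This proves the last claim in the de Rham case, and modulo $\sigma$ in the crystalline case. That suffices, since the cyclic bar construction shows that $\Lambda_n$ is $2n$-connective.
\end{proof}

For a $\Z[T]$-module $N$ put $N_T=N\otimes_{\Z[T]}\Z$. The Postnikov triangle $\Sigma\Z\to\Z[T]\to\Z$ gives a natural fibre sequence
\begin{equation}\label{eq:x}
N\longrightarrow N_T\xrightarrow{\ x\ }\Sigma^2N_T\,,
\end{equation}
which respects circle actions and cyclotomic structures.

\begin{lemma}\label{lem:leibniz}
The operator $x$ is locally nilpotent on $\pi_*N_T$. Under the equivalence $(N\otimes_{\Z[T]}N')_T\simeq N_T\otimes_\Z N'_T$ it corresponds to $x\otimes1+1\otimes x$.
\end{lemma}

\begin{proof}
The colimit of $\Z\to\Sigma^2\Z\to\Sigma^4\Z\to\cdots$ is zero, which gives the first claim. The class of $x$ in $\mathrm{Ext}^2_{\Z[T]}(\Z,\Z)=H^2(BT)$ is primitive for the multiplication of $BT$, which gives the second.
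\end{proof}

Thus $x$ is an $E^-_*$-linear derivation of $(\Lambda_T)^-_*$. For a dg category $\cC$ over $R_S$, it acts on the module $(h(\cC)_T)^-_*$ and satisfies the Leibniz rule.

\begin{lemma}\label{lem:base}
We have $\pi_*\Lambda_T=\pi_*E[\beta^{\pm1}]$. The augmentation $\Lambda\to R_S$ factors through an equivariant algebra map $\Lambda_T\to R_S$, which is an equivalence in the de Rham case. Any lift of $\beta$ to $(\Lambda_T)^-_2$ of weight one satisfies $x\beta=c\,t\beta$, with $c=\pm1$ in the de Rham case and $c\in\Z_p^\times$ in the crystalline case.
\end{lemma}

\begin{proof}
We have $\Lambda_T=\Lambda\otimes_{E[T]}E$. The map from $E[T]$ to the discrete ring $S$, the weight zero part of $R_S$, factors uniquely through $E$. So the first two statements follow from Proposition \ref{prop:circle}.

For reasons of weight and degree, $x\beta=c\,t\beta$ with $c\in E^-_0$. Connes' operator sends $\beta$ to $\pm\beta\epsilon$. Hence $\Lambda_1$ is induced from the trivial subgroup of $S^1$, and $\Lambda_1^{hS^1}[1/t]=0$. By \eqref{eq:x}, $c$ is a unit in the degree zero part of $E^-_*[1/t]$, which is $S$ or $W$. Finally, the construction is defined over $\Z$, respectively over $\F_p$.
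\end{proof}

From now on we divide $x$ by $c$, and we set $\nabla=t^{-1}x$ whenever $t$ is invertible. Then $\nabla t=0$ and $\nabla u=u$, so $\nabla$ is a connection along $u\partial_u$.

\begin{remark}
In the de Rham case $h(\cC)_T=\HH(\cC/R_S)$, and \eqref{eq:x} is the triangle
\[
\HH(\cC/S)\to\HH(\cC/R_S)\to\Sigma^2\HH(\cC/R_S)\otimes_{R_S}\Omega^1_{R_S/S}
\]
that defines the Gauss-Manin connection \cite[\S3]{PVV}. So $\nabla$ is the Gauss-Manin connection along $\beta\partial_\beta$, which by homogeneity is the canonical connection on $\HP_*(\cC)$ of \cite{K,S}. Some authors shift it by $1/2$ on the odd part.
\end{remark}

\section{The Cyclotomic Frobenius}

For an interval $I\subset(0,\infty)$ let $\cO^b_I$ be the ring of Laurent series in $u$ over $K$ that converge and are bounded on the annulus $|u|\in I$. Let $\cO_\cE$ be the $p$-adic completion of $W((u))$, and put
\[
\cK=W((u))[1/p]\,,\qquad\cE=\cO_\cE[1/p]\,.
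\]
By Weierstrass preparation, every ideal of $\cK$ or of $\cO^b_{[1/p,1)}$ is generated by a polynomial. So no nonzero proper ideal is stable under $u\partial_u$, and every finitely generated module with a connection over these rings is free.

Let $\B=\THH(R_k)_T$, a cyclotomic $E_\infty$-ring. By Lemma \ref{lem:base}, $\B^-_0$ is the $u$-adic completion of $W[u,s]/(us-p)$, where $s=\sigma/\beta$. Together with \eqref{eq:tate} this gives
\[
\B^-_*[1/p]=\cO^b_{[1/p,1)}[t^{\pm1}]\,,\qquad\pi_*\widehat\B=\cO_\cE[t^{\pm1}]\,.
\]

\begin{lemma}\label{lem:phi}
There is a unique weight one lift of $\beta$ to $\B^-_2$, defined over $\F_p$, for which $\varphi(u)=-pu^p$.
\end{lemma}

\begin{proof}
Let $k=\F_p$ and take any lift. Since $x$ commutes with $\varphi$ and $\varphi(t)=pt$, we have $\nabla\varphi(\beta)=p\,\varphi(\beta)$. Therefore $\varphi(\beta)=c\,\beta^pt^{p-1}$ with $c\in\Z_p$.

To compute $c$ modulo $p$, we map to $R_k^{tC_p}$. The composite $R_k\to\B\to\B^{tC_p}\to R_k^{tC_p}$ is the Tate-valued Frobenius \cite[\S IV.2]{NS}. It sends $\beta$ to the composite of the diagonal $S^2\to(S^2)^{\wedge p}$ with the equivariant $p$-th power of $\beta$. This power takes values in the weight $p$ part $k[2p]$ of $R_k$, so it is the Thom class of the complex regular representation of $C_p$. The composite is thus $\beta^p$ times the Euler class $\prod_{j=1}^{p-1}(jt)=-t^{p-1}$, and $c\equiv-1\pmod p$.

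Multiplying the lift by $a\in1+p\Z_p$ multiplies $c$ by $a^{1-p}$. Exactly one $a$ gives $c=-1$.
\end{proof}

We fix this lift. By continuity, $\varphi$ acts on Laurent series by the Witt vector Frobenius on coefficients and the substitution \eqref{eq:phi}. For $\cC$ saturated over $k$, put
\[
M(\cC)=\THH(\cC)_T=\THH(\cC)\otimes_{\THH(R_k)}\B\,,\qquad\cM_*(\cC)=M(\cC)^-_*[1/p]\,.
\]
Then $M$ is a symmetric monoidal functor to dualizable cyclotomic $\B$-modules. By Lemma \ref{lem:perfect}, $\cM_i(\cC)$ is a finitely generated module with connection over $\cO^b_{[1/p,1)}$. Hence it is free, and $\cM_*$ satisfies the K\"unneth formula.

\begin{proposition}\label{prop:cartier}
The cyclotomic structure induces a $\varphi$-semilinear map $\Phi\colon\cM_i(\cC)\to\cM_i(\cC)\otimes\cE$ with the following properties.
\begin{enumerate}
\item $\nabla\Phi=p\,\Phi\nabla$, and $\Phi$ takes a basis to a basis.
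\item $\cM_i(\cC)\otimes\cE$ contains a $\nabla$-stable $\cO_\cE$-lattice $L$ such that $\nabla^p-\nabla$ is nilpotent on $L/pL$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by duality as in \cite{AMN,Mat}. By Lemma \ref{lem:perfect}, both sides of
\[
\varphi\colon M^{hS^1}\otimes_{\B^{hS^1},\varphi}\widehat\B\longrightarrow\widehat M\simeq M^{hS^1}\otimes_{\B^{hS^1}}\widehat\B
\]
are symmetric monoidal functors of the dualizable cyclotomic $\B$-module $M$. A monoidal natural transformation is an equivalence on dualizable objects \cite[Proposition 4.6]{AMN}. Take $M=M(\cC)$ and invert $p$. This gives $\Phi$ and shows that it preserves bases. The relation with $\nabla$ follows from $x\varphi=\varphi x$ and $\varphi(t)=pt$.

Let $L_*$ be the $\cO_\cE[t^{\pm1}]$-span of $\Phi(M^-_*)$. It is a $\nabla$-stable graded lattice. For $m\in M^-_*$, Lemma \ref{lem:leibniz} gives $n$ and $m'$ with $x^nm=tm'$. Then $\nabla^n\Phi(m)=p\,t^{1-n}\Phi(m')\in pL_*$. So $L_*/p$ is spanned by vectors killed by powers of $\nabla$, and the linear operator $\nabla^p-\nabla$ is nilpotent on it.
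\end{proof}

\begin{remark}\label{rem:rank}
We have $M(\cC)^{hS^1}/(u,s)\simeq\HH(\cC/R_k)$. If the latter is concentrated in one parity, Nakayama's lemma shows that $M(\cC)^-_*$ is free at the maximal ideal $(u,s)$, with fibre $\HH_*(\cC/R_k)$. For matrix factorizations of an isolated critical point, the total rank of $\cM_0\oplus\cM_1$ is therefore the Milnor number.
\end{remark}

\section{Analytic Continuation}

Let $K\langle u^{-1}\rangle$ be the ring of series in $u^{-1}$ whose coefficients tend to zero.

\begin{lemma}\label{lem:factor}
$\GL_n(\cE)=\GL_n(\cK)\cdot\GL_n(K\langle u^{-1}\rangle)$.
\end{lemma}

\begin{proof}
We have $\cO_\cE=W[[u]]+W\langle u^{-1}\rangle$. By successive approximation, a matrix over $\cO_\cE$ congruent to $1$ modulo $p$ lies in $\GL_n(W[[u]])\cdot\GL_n(W\langle u^{-1}\rangle)$. An element of $\cE^\times$ is a unit of $\cK$ times an element of $1+p\cO_\cE$, so the lemma holds for $n=1$. Factoring the determinant, we reduce to $g\in\SL_n(\cE)$. Since $\cE$ is a field, $g$ is a product of elementary matrices. Since $\cK$ is dense in $\cE$, there is $g_0\in\SL_n(\cK)$ with $g_0^{-1}g$ congruent to $1$ modulo $p$.
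\end{proof}

Put $r_0=1/p$ and $r_{n+1}=(p\,r_n)^{1/p}$. Then $r_1=1$, and $r_n$ increases to $r_\infty=p^{1/(p-1)}$. Pullback by $\varphi$ takes functions on $|u|\in[r_m,r_n)$ to functions on $|u|\in[r_{m+1},r_{n+1})$.

\begin{theorem}\label{thm:robba}
Let $\cC$ be saturated over $k$. Then $\cM_i(\cC)$ extends canonically to a vector bundle with connection $\cV_i(\cC)$ on the annulus $r_0\le|u|<r_\infty$, with a horizontal isomorphism $\varphi^*\cV_i(\cC)\cong\cV_i(\cC)$ over $1\le|u|<r_\infty$. The construction is compatible with functors, tensor products and extension of $k$. If $\cC=\cD\otimes_kR_k$, with $\cD$ a smooth and proper $\Z$-graded category, then $\cV_i(\cC)$ is the constant bundle with fibre $\TP_i(\cD)[1/p]$ and its cyclotomic Frobenius.
\end{theorem}

\begin{proof}
Write $\cM=\cM_i(\cC)$. By Proposition \ref{prop:cartier}, $\Phi$ embeds the free $\cO^b_{[r_1,r_2)}$-module $\varphi^*\cM$ horizontally in $\cM\otimes\cE$. Let $\cN=\cM\cap\varphi^*\cM$, which is stable under $\nabla$. Lemma \ref{lem:factor}, applied to the matrix of $\Phi$, shows that $\cM$ and $\varphi^*\cM$ have a common basis. Since
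\[
\cO^b_{[r_0,r_1)}\cap\cO^b_{[r_1,r_2)}=\cO^b_{[r_0,r_2)}
\]
inside $\cE$, the module $\cN$ is free over $\cO^b_{[r_0,r_2)}$ on this basis. It restricts to $\cM$ and to $\varphi^*\cM$ on the two halves of the annulus.

The bundle $(\varphi^n)^*\cN$ lives over $[r_n,r_{n+2})$. It agrees with $(\varphi^{n+1})^*\cN$ over $[r_{n+1},r_{n+2})$, where both are $(\varphi^{n+1})^*\cM$. These annuli form an admissible cover without triple intersections. Gluing gives $\cV_i(\cC)$, and shifting $n$ gives the isomorphism.

The definition of $\cN$ involves no choices, and common bases show that it commutes with tensor products and extension of $k$. The last statement follows from $M(\cD\otimes R_k)=\THH(\cD)\otimes_{\THH(k)}\B$. Here $x$ acts on the second factor, and the first lies in the thick subcategory generated by $\THH(k)$ \cite{AMN}.
\end{proof}

\begin{remark}\label{rem:WD}
Adjoin $\pi$ with $\pi^{p-1}=-p$ and $\varphi(\pi)=\pi$, and put $v=\pi u$. Then $\varphi(v)=v^p$ and the outer radius becomes $|v|=1$. So $\cV_i(\cC)$ is a $(\varphi,\nabla)$-module over the Robba ring. For $k=\F_q$ with $q=p^e$, the $p$-adic local monodromy theorem of Andr\'e, Kedlaya and Mebkhout gives an exact tensor functor from such modules to Weil-Deligne representations of $k((v))$ \cite{Mar}. We denote the image of $\cV_i(\cC)$ by $V_i(\cC)$. A constant module gives an unramified representation with zero monodromy operator, on which Frobenius acts by $\varphi^e$.
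\end{remark}

\section{Comparison with Periodic Cyclic Homology}

Let $\cA$ be saturated over $W$ and put $\cH_*(\cA)=\HP_*(\cA)[1/p]$. By Lemma \ref{lem:perfect}, $\cH_i(\cA)$ is a finitely generated $\cK$-module with connection, hence free. We compare it with $\cM_i(\cA_k)$ by means of the weight graded $E_\infty$-ring with $S^1$-action
\[
\B'=\B\otimes_{\THH(R_W)}R_W\,.
\]
The module $M'=\THH(\cA)\otimes_{\THH(R_W)}\B'$ satisfies
\begin{equation}\label{eq:two}
M(\cA_k)\otimes_\B\B'\simeq M'\simeq\HH(\cA/R_W)\otimes_{R_W}\B'\,.
\end{equation}
It has the form $N_T$ in two ways. For the crystalline circle, $N=\HH(\cA/R_W)\otimes_WD$. For the de Rham circle, $N=M(\cA_k)\otimes_{\THH(W)}W$. We obtain two $D$-linear operators $x_1$ and $x_2$ on $M'$ and on $\B'$, both satisfying the Leibniz rule. By \eqref{eq:x}, the operator $x_1$ extends $x$ on $M(\cA_k)$ and kills the image of $\HH(\cA/R_W)$, while $x_2$ extends $x$ on $\HH(\cA/R_W)$ and kills the image of $M(\cA_k)$.

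Let $t_1,\beta_1$ and $t_2,\beta_2$ be the classes in $\B'^-_*$ coming from $\B$ and from $R_W$, respectively. The classes $t_1,t_2\in D^-_{-2}$ differ by a unit, and $\rho(t_1)=\rho(t_2)=t$. By the first description $\B'=R_W\otimes_WP$, where $P=D_T$ is the weight zero part.

\begin{lemma}\label{lem:P}
The ring $P$ is even, and there are $\xi_j\in P^-_{2j}$ with $\xi_0=1$ and $x_1\xi_{j+1}=\xi_j$ such that $P^-_{2n}=\prod_{j\ge0}D^-_{2n-2j}\,\xi_j$. The finite sums form a $t$-adically dense subring $P^f\subset P^-_*$.
\end{lemma}

\begin{proof}
Since $D$ is even, \eqref{eq:x} shows that $x_1$ is injective on the odd homotopy groups of $P$. These vanish because $P$ is connective. So $x_1$ is surjective on $\pi_*P$ and on $P^-_*$, with kernels $\pi_*D$ and $D^-_*$. This gives the $\xi_j$ and shows that their images form a basis of $\pi_*P$ over $\pi_*D$. The product formula holds modulo $t$, hence it holds by completeness. The finite sums are the elements killed by a power of $x_1$, and these form a subring.
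\end{proof}

Let $a=\beta_1/\beta_2\in P^-_0$. Then $x_1a=t_1a$ and $x_2a=-t_2a$, and the image of $a$ in $\pi_0P=k$ is $1$.

\begin{proposition}\label{prop:chi}
There is a unique graded ring homomorphism $\chi\colon P^-_*\to K[t^{\pm1}]$ extending $\rho$ such that $\chi(a)=1$ and
\begin{equation}\label{eq:est}
\ord\big(t^n\chi(y)\big)\ge\max(0,n/6)\qquad\text{for all }y\in P^-_{2n}\,.
\end{equation}
It satisfies $\chi\circ(x_1+x_2)=0$.
\end{proposition}

\begin{proof}
The $\Q$-algebra $P^f\otimes_{D^-_*,\rho}K[t^{\pm1}]$ has the locally nilpotent derivation $x_1$, with kernel $K[t^{\pm1}]$ and $x_1\xi_1=1$. It is therefore the polynomial ring $K[t^{\pm1}][\xi_1]$. For $c\in pW$ let $\chi_c$ be the homomorphism on $P^f$ with $\chi_c(\xi_1)=c/t$, and put $h_j=t^j\chi_c(\xi_j)$.

The elements $\eta_j=\xi_1\xi_{j-1}-j\xi_j$ satisfy $\eta_1=0$ and $x_1\eta_j=\eta_{j-1}$. Hence there are $b_i\in D^-_{2i}$ with $\eta_j=\sum_{i=2}^jb_i\xi_{j-i}$ for all $j$. Writing $\bar b_i=t^i\rho(b_i)$, we get $jh_j=ch_{j-1}-\sum_i\bar b_ih_{j-i}$, that is,
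\begin{equation}\label{eq:exp}
\sum_{j\ge0}h_jz^j=\exp\Big(cz-\sum_{i\ge2}\frac{\bar b_i}{i}z^i\Big)\,.
\end{equation}
By Lemma \ref{lem:rho} and the inequality $\ord(i)\le i/3$, the coefficient of $z^i$ in the exponent has valuation at least $1/2+i/6$. Since $\ord(m!)\le m/2$, it follows that $\ord(h_j)\ge j/6$. For $d\in D^-_{2n-2j}$ we then have
\[
\ord\big(t^n\chi_c(d\,\xi_j)\big)\ge\max(j,n)/6\,.
\]
So $\chi_c$ extends to $P^-_*$ and satisfies \eqref{eq:est}. That estimate implies $t$-adic continuity, so the extension is a ring homomorphism. Conversely, every extension of $\rho$ satisfying \eqref{eq:est} is some $\chi_c$.

From $x_1a=t_1a$ we get $a=a_0\sum_jt_1^j\xi_j$, where $a_0\in D^-_0$ reduces to $1$. Thus $\rho(a_0)\in1+pW$. By \eqref{eq:exp},
\[
\chi_c(a)=\rho(a_0)\exp\Big(c-\sum_{i\ge2}\bar b_i/i\Big)\,,
\]
which equals $1$ for exactly one $c\in pW$. This defines $\chi$.

Finally, $\chi\circ(x_1+x_2)$ and $\chi\circ x_1$ are continuous $D^-_*$-linear derivations along $\chi$. Such a derivation is determined by its value on $\xi_1$, so the first is a constant multiple of the second. Their values on $a$ are $0$ and $t$, so the constant is zero.
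\end{proof}

\begin{theorem}\label{thm:comparison}
Let $J=(p^{-1/6},1)$. There is a horizontal isomorphism
\[
\cM_*(\cA_k)\otimes\cO^b_J\cong\cH_*(\cA)\otimes\cO^b_J\,,
\]
natural in $\cA$ and compatible with tensor products and extension of $k$.
\end{theorem}

\begin{proof}
The ring $\B'^-_*$ is the $t$-adic completion of $P^-_*[\beta_2^{\pm1}]$. Extend $\chi$ to it termwise by $\chi(\beta_2)=u/t$. By \eqref{eq:est}, an element of degree zero goes to a series $\sum c_nu^n$ with $\ord(c_n)\ge\max(0,-n/6)$. We obtain a ring homomorphism
\[
\chi\colon\B'^-_*[1/p]\longrightarrow\cO^b_J[t^{\pm1}]\,.
\]
Since $\chi(a)=1$, it restricts to the inclusion of Laurent series on both $\B^-_*$ and $(R_W)^-_*$. By Proposition \ref{prop:chi} it intertwines $x_1+x_2$ with $t\,u\partial_u$.

Now take homotopy fixed points in \eqref{eq:two}, using Lemma \ref{lem:perfect}, and invert $p$. This also inverts $t_1$ and $t_2$. Since $\cM_*$ and $\cH_*$ are free, we find
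\[
\cM_*(\cA_k)\otimes\B'^-_*[1/p]\cong M'^-_*[1/p]\cong\cH_*(\cA)\otimes\B'^-_*[1/p]\,.
\]
The operator $x_1+x_2$ restricts to $x$ on $\cM_*(\cA_k)$ and on $\cH_*(\cA)$. Base change along $\chi$ therefore gives a horizontal isomorphism. Each step is natural and symmetric monoidal.
\end{proof}

\section{The Frobenius Endomorphism}

The next result is due to Chen \cite{C}. We include a short derivation, by the method of Katz, so that nothing below depends on comparing definitions of the connection.

\begin{proposition}\label{prop:regular}
If $\cC$ is saturated over a field $F$ of characteristic zero, then the connection on $\HP_i(\cC)$ is regular singular with rational exponents.
\end{proposition}

\begin{proof}
By To\"en's theorem (\cite{To}; see \cite[Theorem 3.1]{KKM} for general base rings), $\cC$ has a saturated model $\cC_S$ over a subring $S\subset F$ that is smooth over $\Z[1/2]$. By Lemma \ref{lem:perfect}, $\HP_i(\cC_S)$ is finitely generated over $S((u))$. A nonzero element of $S((u))$ becomes a unit once its leading coefficient is inverted in $S$. After localizing $S$ we may thus assume that both $\HP_0(\cC_S)$ and $\HP_1(\cC_S)$ are free, with bases of the form $e,\nabla e,\ldots,\nabla^{n-1}e$. Their formation then commutes with base change. Let $\nabla^n+\sum_jc_j\nabla^j$, with $c_j\in S((u))$, be the operator annihilating $e$.

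Every closed point $S\to k'$ lifts to a map $S\to W(k')$. Nilpotence of the $p$-curvature does not depend on the choice of a stable lattice, by the Jordan-H\"older theorem. So Proposition \ref{prop:cartier}(2) and Theorem \ref{thm:comparison} show that the reduced operator over $k'((u))$ has nilpotent $p$-curvature. Such an operator has coefficients in $k'[[u]]$, and the roots of its indicial polynomial lie in the prime field \cite[Chapter III]{DGS}. As this holds at every closed point, $c_j\in S[[u]]$ and the roots of the indicial polynomial are rational \cite[\S13]{Ka}.
\end{proof}

We extend $\varphi$ to $\cK[t^{\pm1}]$ by \eqref{eq:phi} and $\varphi(t)=pt$.

\begin{theorem}\label{thm:main}
Let $p$ be odd and let $\cA$ be a saturated $\Z/2$-graded dg category over $W$.
\begin{enumerate}
\item The module $\cH_i(\cA)=\HP_i(\cA)[1/p]$ has a basis over $\cK=W((u))[1/p]$ in which $\nabla$ has a constant matrix, with eigenvalues in $\Z_{(p)}$.
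\item There is a canonical $\varphi$-semilinear endomorphism $\Fr$ of $\cH_*(\cA)$ which takes a basis to a basis and satisfies
\[
\nabla\,\Fr=p\,\Fr\,\nabla\,.
\]
It is compatible with functors, tensor products and extension of $k$.
\item The triple $(\cH_*(\cA),\nabla,\Fr)$ depends only on $\cA_k$, and functors between reductions induce morphisms of triples. If $\cA_k=\cD\otimes_kR_k$ with $\cD$ smooth and proper over $k$, the triple is $\TP_*(\cD)\otimes_W\cK$ with the trivial connection and the cyclotomic Frobenius.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\cH=\cH_i(\cA)$ and $\cV=\cV_i(\cA_k)$, and let $n$ be their rank. By Proposition \ref{prop:regular}, $\cH\otimes K((u))$ has a $\nabla$-stable $K[[u]]$-lattice whose residue $C$ has eigenvalues in $\Q\cap[0,1)$. This lattice is spanned by a $\cK$-basis $e$ of $\cH$, because $\GL_n(K((u)))=\GL_n(K[u^{\pm1}])\GL_n(K[[u]])$. There is a unique $G\in\GL_n(K[[u]])$ with $G(0)=1$ such that $w=eG$ satisfies $\nabla w=wC$. As the exponents are rational, $G$ converges near $u=0$ \cite[\S13.2]{Ke}.

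The basis $e$ defines a bundle with logarithmic connection on the disc $|u|<1$. Using Theorem \ref{thm:comparison}, glue it along $|u|\in J$ to the restriction of $\cV$ to $|u|>p^{-1/6}$. The result is a bundle $\cW$ with logarithmic connection on the disc $|u|<r_\infty$.

For $0<r<r_\infty$ let $IR(r)\le1$ be the intrinsic generic radius of convergence of $\cW$ at radius $r$. The function $\log IR$ is concave in $\log r$ \cite[Theorem 11.3.2]{Ke}. It is constant for small $r$, where $\cW$ is given by the constant matrix $C$. Hence it is nonincreasing. Because $\cV$ has a Frobenius structure, $IR(r)\to1$ as $r\to r_\infty$ \cite[Theorem 17.2.1]{Ke}. Therefore $IR(r)=1$ for all $r$.

The connection $u\partial_u+\alpha$ has $IR=1$ only if $\alpha\in\Z_p$, so the eigenvalues of $C$ lie in $\Z_{(p)}\cap[0,1)$. For a logarithmic connection on an open disc with such exponents and with $IR=1$, Christol's transfer theorem \cite[\S13.7]{Ke} states that the formal basis $w$ converges, and is a basis, on the whole disc.

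Let $e'$ be a basis of the module $\cN$ from the proof of Theorem \ref{thm:robba}. By Theorem \ref{thm:comparison}, $e$ and $e'$ differ by a matrix in $\GL_n(\cO^b_J)$. Both $w$ and $e'$ are bases of $\cW$ on the closed annulus $p^{-1/7}\le|u|\le1$. Thus $G$ and $G^{-1}$ converge on the open unit disc and are bounded near its boundary. This means that $G\in\GL_n(W[[u]][1/p])$, which proves (1).

Let $\cH^{\rm fin}\subset\cH$ be the set of vectors that lie in a finite dimensional $\nabla$-stable $K$-subspace. Expansion in the basis $w$ shows that $\cH^{\rm fin}$ is the $K[u^{\pm1}]$-span of $w$, so that $\cH=\cH^{\rm fin}\otimes_{K[u^{\pm1}]}\cK$. The same expansion identifies $\cH^{\rm fin}$ with the set of $\nabla$-finite sections of $\cV$ on any annulus $r<|u|<r_\infty$ with $r\ge p^{-1/6}$. This identification is analytic continuation in $\cW$. It is therefore independent of the bases, natural, and compatible with tensor products.

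Near the outer radius, the Frobenius structure of $\cV$ has a matrix $\sum_mF_mu^m$ in the basis $w$. Horizontality reads
\[
(m+C)F_m=p\,F_m\,\varphi(C)\,.
\]
So $F_m=0$ unless $m=p\alpha'-\alpha$ for two eigenvalues $\alpha,\alpha'$ of $C$. The matrix is thus a Laurent polynomial, and by the same argument so is its inverse. Hence the Frobenius preserves $\cH^{\rm fin}$, and we define $\Fr$ to be its semilinear extension to $\cH$. Since $\cH^{\rm fin}$ with all its structure has been recovered from $\cV$, parts (2) and (3) follow from Theorem \ref{thm:robba}.
\end{proof}

Let $\cH^\alpha\subset\cH^{\rm fin}$ be the generalized eigenspace of $\nabla$ with eigenvalue $\alpha\in\Z_{(p)}$, and put $N=\nabla-\alpha$ on it. Then $u\cH^\alpha=\cH^{\alpha+1}$. Multiplication by $p$ is injective on $\Z_{(p)}/\Z$, so $\Fr$ restricts to semilinear bijections
\begin{equation}\label{eq:alpha}
\Fr\colon\cH^\alpha\to\cH^{p\alpha}\,,\qquad N\,\Fr=p\,\Fr\,N\,.
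\end{equation}

\begin{corollary}\label{cor:linear}
The pullback of $\cH_i(\cA)$ under $u\mapsto pu$ is naturally isomorphic to $\cH_i(\cA)$ as a $\cK$-module with connection.
\end{corollary}

\begin{proof}
Act on $\cH^\alpha$ by $p^{\lfloor\alpha\rfloor}$ and extend semilinearly, using Theorem \ref{thm:main}(1).
\end{proof}

\begin{corollary}
If $\cC$ is saturated over $\C$, the monodromy of $\HP_i(\cC)$ is conjugate to a matrix with rational entries.
\end{corollary}

\begin{proof}
Choose $S$ as in the proof of Proposition \ref{prop:regular}. For almost all $p$ it has a closed point $S\to k$ of characteristic $p$. Lifting \'etale coordinates at this point to algebraically independent elements gives an embedding $S\subset W$. By \eqref{eq:alpha}, the monodromy has the same Jordan blocks at $e^{2\pi i\alpha}$ and at $e^{2\pi ip\alpha}$. By Dirichlet's theorem, the Jordan blocks at a root of unity depend only on its order. So the invariant factors of the monodromy are rational polynomials.
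\end{proof}

\section{Quasi-homogeneous Potentials}

Let $k=\F_q$. Let $f\in k[z_1,\ldots,z_n]$ be quasi-homogeneous of degree $d$ for positive weights prime to $p$, with an isolated critical point at the origin. Assume that $d$ divides $q-1$. Let $E_f$ be the endomorphism algebra of the Koszul matrix factorization of the origin. By \cite{D}, the category $\MF(f)$ of matrix factorizations is Morita equivalent to $E_f$ and is saturated, and $\MF(f)\otimes\MF(g)\simeq\MF(f\oplus g)$. These facts rest on the Jacobian ideal containing a power of $(z_1,\ldots,z_n)$, and do not depend on the characteristic.

A \emph{Weil number of weight $j$} is an algebraic number which is a unit away from $p$ and has absolute value $q^{j/2}$ in every complex embedding.

\begin{theorem}\label{thm:weil}
On the Weil-Deligne representation $V_i(\MF(f))$ the monodromy operator vanishes, inertia acts through characters of order dividing $d$, and the eigenvalues of Frobenius are Weil numbers of weight $-i$.
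\end{theorem}

\begin{proof}
Let $g$ be the sum of $d$ copies of $f$ in disjoint variables, and let $\cD$ be the $\Z$-graded category of graded matrix factorizations of $g$. By Orlov's theorem \cite{O}, $\cD$ differs by an exceptional collection from the derived category of the smooth projective tame stack $\{g=0\}$. The latter is an admissible subcategory of the derived category of a smooth projective variety $Y$ \cite{BLS}. The group $\TP_m(Y)[1/p]$ is filtered with graded pieces $H^{2j-m}_{\rm crys}(Y)(j)[1/p]$ \cite{BMS}. By \cite{KM} and the additivity of $\TP$, the eigenvalues of Frobenius on $\TP_m(\cD)[1/p]$ are Weil numbers of weight $-m$.

The group $\mu_d$ acts on the variables through their weights. In $\cD$ the twist $(d)$ is the shift $[2]$, and the twists of the Koszul factorization generate. Hence $\cD\otimes R_k$ is Morita equivalent to $E_g\rtimes\mu_d$. Induction from $E_g$ followed by restriction is the sum of the autoequivalences given by the elements of $\mu_d$. So $V_m(\MF(g))^{\mu_d}$ is a direct summand of $V_m(\cD\otimes R_k)$. By Theorem \ref{thm:robba} it is unramified of weight $-m$, with zero monodromy operator.

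Let $U\subseteq V_i(\MF(f))$ be an eigenspace of $\mu_d$. The K\"unneth formula gives $U^{\otimes d}\subseteq V_{di}(\MF(g))^{\mu_d}$. Therefore the monodromy operator vanishes on $U$, and each element of inertia acts on $U$ as a scalar $d$-th root of unity. The $d$-th power of each eigenvalue of Frobenius on $U$ is a Weil number of weight $-di$.
\end{proof}

\section{Examples}

\begin{example}
Let $k=\F_p$, and let $\cA$ be the Clifford algebra over $R_W$ on a generator $\theta$ of degree one with $\theta^2=\beta$. It describes a quadratic potential in one variable. Its Hochschild homology is free on the class of $\theta$. Let $\tilde\theta\in\cH_1(\cA)$ be the eigenvector of $\nabla$ with leading term $\theta$.

Over $W(\F_{p^2})$, which contains $i=\sqrt{-1}$, the algebra $\cA\otimes\cA$ is a matrix algebra of rank $(1|1)$, in which $\theta\otimes\theta$ has supertrace $\pm2i\beta$. The eigenvector $\tilde\theta\otimes\tilde\theta$ therefore corresponds to $\pm2i\beta$, and $\nabla\tilde\theta=\frac12\tilde\theta$. By \eqref{eq:alpha},
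\[
\Fr(\tilde\theta)=\lambda\,u^{(p-1)/2}\,\tilde\theta
\]
for some $\lambda\in\Q_p$. Since $\varphi(i\beta)=-i^pu^{p-1}\beta$, compatibility with tensor products gives $\lambda^2=(-1)^{(p+1)/2}$. By Wilson's theorem,
\[
\lambda^4=1\,,\qquad\lambda\equiv\pm\Big(\frac{p-1}{2}\Big)!\pmod p\,.
\]
Up to sign this is the value predicted in \cite{K}. The eigenvalue found in \cite[Example 10.1]{AP} is $p\kappa^{(p-1)/2}\big((\frac{p-1}{2})!+O(p)\big)$, where $(\kappa\pi)^{p-1}=p$. To leading order and up to sign, the rescaling anticipated there is thus division by $p\kappa^{(p-1)/2}$.
\end{example}

\begin{example}
Let $f=z^d$ over $\F_q$, with $d\ge3$ dividing $q-1$. The Hochschild homology of $\MF(f)$ is odd, with basis $z^{a-1}dz$ for $0<a<d$. By Remark \ref{rem:rank}, $V_1(\MF(f))$ is a sum of lines $U_\psi$, one for each nontrivial character $\psi$ of $\mu_d$.

In the proof of Theorem \ref{thm:weil}, $\cD$ is now the derived category of the Fermat hypersurface $X\subset\mathbb P^{d-1}$ of degree $d$, compatibly with the action of $\mu_d^{\,d}$. So $U_\psi^{\otimes d}$ is the eigenline of the character $(\psi,\ldots,\psi)$ in $H^{d-2}_{\rm crys}(X)(d-1)[1/p]$. By Weil's computation \cite{We}, Frobenius acts on this line by $(\tau/q)^d$ up to a root of unity, where $\tau$ is the Gauss sum of the corresponding multiplicative character.

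Up to roots of unity, the eigenvalues on $V_1(\MF(f))$ are therefore the numbers $\tau/q$. For $q=p$, the Gross-Koblitz formula identifies them, again up to roots of unity, with the eigenvalues
\[
p^{-1}\pi^{(p-1)a/d}\,\Gamma_p(a/d)\,,\qquad0<a<d\,,
\]
computed on the untwisted sector of the Berglund-H\"ubsch complex in \cite[Proposition 3.4]{AP2}.
\end{example}

\end{document}
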